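\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\LA}{\mathcal L_{\mathcal A}}
\newcommand{\Edf}{\mathbf E^{\mathrm{df}}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\angles}[1]{\langle #1 \rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Sharp well-posedness of 2d Maxwell-Dirac]{The sharp range of global well-posedness for the Maxwell-Dirac system in two space dimensions}
\author{Claude}
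\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q40; 35L70}

\begin{document}

\begin{abstract}
D'Ancona and Selberg proved global well-posedness of the 2d Maxwell-Dirac system for a spinor in $L^2$ and an electromagnetic field in $H^{-1/2}$. We show that $H^{-1/2}$ can be replaced by $H^\sigma$ if and only if $-3/4\le\sigma<-1/4$. For $\sigma\ge-1/4$ the field exhibits norm inflation. For $\sigma<-3/4$ a positive amount of charge can collapse to a point in arbitrarily short time, and the solution map has no continuous extension to any open set of data. To reach $\sigma=-3/4$ we construct a unitary Dirac flow in the rough free field. We control the self-interaction along this flow by using the positivity of the fundamental solution of the 2d wave equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In two space dimensions (2d), and in the Lorenz gauge $\partial^\mu A_\mu=0$, a spinor $\psi\colon\R^{1+2}\to\C^2$ and a real potential $A_\mu$ are coupled by the Maxwell-Dirac system (MD)
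\begin{equation}\label{MD}
 (-i\bal^\mu\partial_\mu+M\boldsymbol\beta)\psi=A_\mu\bal^\mu\psi,
 \qquad \square A_\mu=-J_\mu,
 \qquad J^\mu=\angles{\bal^\mu\psi,\psi}.
\end{equation}
Our conventions are those of \cite{DS}. The metric is $\diag(-1,1,1)$, $\square=-\partial_t^2+\Delta$, $M\in\R$, $\bal^0=I$, and $\bal^1,\bal^2,\boldsymbol\beta$ are the Pauli matrices. We write $J=(\rho,\mathbf J)$ and $\bal=(\bal^1,\bal^2)$. The electric and magnetic fields are $\mathbf E=\nabla A_0-\partial_t\mathbf A$ and $B=\partial_1A_2-\partial_2A_1$. Since $\nabla\cdot\mathbf E=\rho$, the independent part of the field is $F=(\Edf,B)$, where $\Edf$ is the divergence-free part of $\mathbf E$.

The energy of MD is indefinite, and the large data theory rests on the conservation of the charge $\norm{\psi(t)}_{L^2}^2$. Global existence in 1d is due to Chadam \cite{Ch}. In 2d, Gr\"unrock and Pecher \cite{GP} treated the Dirac-Klein-Gordon system (DKG) by the iteration scheme of Colliander, Holmer and Tzirakis \cite{CHT}. D'Ancona and Selberg refined that scheme, combined it with the null structure found in \cite{DFS2}, and obtained the following.

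\begin{theorem}\label{DSthm} \emph{(\cite{DS}.)}
2d MD is globally well posed for $\psi(0)\in L^2$ and $F(0)\in H^{-1/2}$, provided the part of $F(0)$ at frequencies $|\xi|<1$ is in $\dot B^0_{2,1}$. Higher regularity persists.
\end{theorem}

Selberg and Tesfahun \cite{ST} proved ill-posedness for $\psi(0)\in H^s$, $s<0$, so the assumption on the spinor is optimal. This leaves the question of which spaces $H^\sigma$ are admissible for the field. The scaling exponent is $\sigma=-1$. Pecher \cite{Pe} proved local well-posedness in the temporal gauge for a range of exponents that includes $\psi(0)\in H^\delta$, $F(0)\in H^{-3/4+\delta}$ for small $\delta>0$. For DKG with $L^2$ spinor, D'Ancona, Foschi and Selberg \cite{DFS1} proved local well-posedness in the range corresponding to $-3/4<\sigma<-1/4$, and showed that their bilinear estimates fail outside its closure.

We answer the question for MD. \emph{Global well-posedness holds for $-3/4\le\sigma<-1/4$, and for all other $\sigma$ even local well-posedness fails.} There are three main difficulties.

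\begin{enumerate}
\item At $\sigma=-3/4$ the estimate for the interaction of the spinor with the free field loses a power of the logarithm of the frequency. We therefore put the free field into the linear operator. The loss turns out to be just small enough that no charge escapes to infinite frequency, and we obtain a unitary flow.
\item The self-interaction has to be estimated along this rough flow. In place of the quadrilinear estimate of \cite{DS} we use the fact that in 2d the self-induced potential is a semidefinite matrix. We prove a smoothing estimate for it in the sense of Kato \cite{Ka}, in which the current enters only through its charge. This gives bounds on arbitrarily long time intervals directly.
\item For $\sigma<-3/4$ the norm of the spinor cannot inflate, and the failure of a multilinear estimate would not rule out continuous dependence. We construct instead a free field which drives the charge to infinite frequency in finite time.
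\end{enumerate}

\emph{Notation.} We write $\norm\cdot$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\R^2)$ or $L^2(\R^{1+2})$. The Fourier transforms on these spaces are $\widehat f(\xi)$ and $\widetilde u(\Xi)$, where $\Xi=(\tau,\xi)$, and $\Proj$ with a subscript is a sharp Fourier cutoff. We put $D=-i\nabla$, $\angles\xi=(1+|\xi|^2)^{1/2}$, $\xi^\perp=(-\xi_2,\xi_1)$ and
$$
 \cL=-i\bal^\mu\partial_\mu,\qquad \Pi(\omega)=\tfrac12(I+\omega\cdot\bal)\quad(\omega\in\mathbb S^1).
$$
Components of spinors refer to an orthonormal basis in which
\begin{equation}\label{Basis}
 \bal^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 \bal^2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}

\section{Main results}\label{Main}

\subsection{Global well-posedness}
We keep the low frequency condition of \cite{DS}, and take data $(\psi_0,F_0)$ in $\cD^\sigma=L^2\times\cF^\sigma$, where
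$$
 \norm F_{\cF^\sigma}=\norm{\Proj_{|\xi|\ge1}F}_{H^\sigma}+\sum_{n\le0}\norm{\Proj_{2^{n-1}\le|\xi|<2^n}F}.
$$
The gauge is also fixed as in \cite{DS}: at $t=0$,
$$
 A_0=\partial_tA_0=0,\qquad \mathbf A=\nabla^\perp\Delta^{-1}B_0,\qquad
 \partial_t\mathbf A=-\Edf_0-\nabla\Delta^{-1}|\psi_0|^2 .
$$
Call the data \emph{regular} if $\psi_0\in H^m$ and $F_0\in\cF^m$ for all $m$. Regular data are dense in $\cD^\sigma$, and they have global regular solutions by Theorem \ref{DSthm}. This is our only use of that theorem.

\begin{theorem}\label{GWP}
Let $-3/4\le\sigma<-1/4$. For every $T>0$, the map taking regular data to the solution $(\psi,F)$ has a unique continuous extension
$$
 \cD^\sigma\longrightarrow C([-T,T];\cD^\sigma).
$$
The resulting solutions satisfy \eqref{MD} in the sense of distributions and conserve charge. They are unique in the class of mild solutions defined in section \ref{Nonlinear}.
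\end{theorem}

Time reversal preserves MD up to the sign of $M$, so we consider only $0\le t\le T$.

\subsection{Ill-posedness}
The next two theorems show that for the remaining $\sigma$ there is no continuous extension, even near the origin and for short time.

\begin{theorem}\label{Collapse}
Let $\sigma<-3/4$ and let $\mathcal O\subset\cD^\sigma$ be open and nonempty. For every sufficiently small $T>0$ there are regular data $(\psi_0,F_{0,j})$ converging to a point of $\mathcal O$, and radii $r_j\to0$, such that the solutions satisfy
$$
 \liminf_{j\to\infty}\int_{|x-(T,0)|\le r_j}|\psi^{(j)}(T,x)|^2\,dx>0 .
$$
In particular, no subsequence of $\psi^{(j)}(T)$ converges in $L^2$.
\end{theorem}

\begin{theorem}\label{Inflation}
Given $Q,T>0$, there are data $(\psi_{0,j},0)$, with $\psi_{0,j}\in C_c^\infty$ and $\norm{\psi_{0,j}}^2=Q$, whose solutions satisfy $\norm{F_j(t)}_{H^{-1/4}}\to\infty$ for every $t\in(0,T]$.
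\end{theorem}

\subsection{The linear flow and the smoothing estimate}
Let
$$
 K(t,x)=\frac1{2\pi}\,\one_{t>|x|}\,(t^2-|x|^2)^{-1/2}
$$
be the forward fundamental solution of $-\square$. Solving for $A_\mu$, we write MD on $[0,T]$ as
\begin{equation}\label{Reduced}
 (\cL-\cA)\psi=(W-V[J])\psi,\qquad
 V[J]=K*\bigl(\one_{[0,T]}(\rho-\mathbf J\cdot\bal)\bigr).
\end{equation}
Since $|\mathbf J|\le\rho$, the matrix $V[J]$ is nonnegative. We write $V[\psi]$ when $J$ is the current of $\psi$.

In \eqref{Reduced}, $\cA=\mathbf A\cdot\bal$ comes from the free wave generated by $\Proj_{|\xi|\ge1}F_0$. In general, by a \emph{free potential} we mean $\cA=\mathbf A\cdot\bal$, where $\mathbf A$ is a real, divergence-free solution of $\square\mathbf A=0$ with frequencies $|\xi|\ge1$ and
$$
 \norm\cA_*=\norm{\mathbf A(0)}_{H^{1/4}}+\norm{\partial_t\mathbf A(0)}_{H^{-3/4}}<\infty .
$$
It is regular if its data lie in every $H^m$. We write $\LA=\cL-\cA$.

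The Hermitian matrix $W$ consists of $-M\boldsymbol\beta$ and the free waves generated by $\Proj_{|\xi|<1}F_0$ and by $\nabla\Delta^{-1}|\psi_0|^2$. The first of these waves has integrable Fourier transform. The second is the convolution of $-|\psi_0|^2$ with $K(t,\cdot)*\frac{x}{2\pi|x|^2}$, which is a bounded function, uniformly in $t$ by scaling. Hence $W\in L^\infty([0,T]\times\R^2)$ depends continuously on the data. The Strichartz estimate $\norm{e^{it|D|}f}_{L^4L^\infty}\lesssim N^{3/4}\norm f$ at frequency $N$ gives, by duality,
\begin{equation}\label{Strichartz}
 \norm{V[J]}_{L^\infty([0,T];H^{1/8})}\lesssim\norm J_{L^\infty([0,T];L^1)}.
\end{equation}
So \eqref{Reduced} makes sense in distributions for every $\psi\in C([0,T];L^2)$.

\begin{theorem}\label{Unitary}
For every free potential $\cA$ there is a strongly continuous family of unitary operators $U(t)$ on $L^2$ with the following property. If $\cA_n$ are regular and $\norm{\cA_n-\cA}_*\to0$, then the solution operators $U_n(t)$ of $\cL_{\cA_n}u=0$, $u(0)=f$, and their adjoints, converge strongly to $U(t)$ and $U(t)^*$, locally uniformly in $t$.
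\end{theorem}

Call $J\in C([0,T];L^1)$ \emph{admissible with charge $Q$} if $|\mathbf J|\le\rho$, $\partial_\mu J^\mu=0$ and $\int\rho\,dx=Q$. Testing the conservation law with a primitive of $\phi\ge0$, evaluated at $t-\omega\cdot x$, gives the flux bound
\begin{equation}\label{Flux}
 \int_0^T\!\!\int\phi(t-\omega\cdot x)\,(\rho-\omega\cdot\mathbf J)\,dx\,dt\le Q\norm\phi_{L^1}\qquad(\omega\in\mathbb S^1).
\end{equation}
For the current of a spinor, $\rho-\omega\cdot\mathbf J=2|\Pi(-\omega)\psi|^2$.

We decompose $K$ according to the distance $d$ from the light cone. Take $0\le\phi\in C_c^\infty((\frac14,1))$ with $\sum_d\phi(r/d)=1$ for $r>0$, the sum being over dyadic $d$. Take a smooth $\chi_T\ge0$ equal to $1$ for $t\le T$ and to $0$ for $t\ge2T$. Set
$$
 K_d=\chi_T(t)\,\phi\Bigl(\frac{t^2-|x|^2}{td}\Bigr)K,\qquad
 V_d=K_d*\bigl(\one_{[0,T]}(\rho-\mathbf J\cdot\bal)\bigr).
$$
Only $d\le8T$ occur, and $V[J]=\sum_dV_d$ for $t\le T$. The kernel $K_d\in C_c^\infty$ is supported in $0<t-|x|<d$ and satisfies $|\partial^\gamma K_d|\lesssim d^{-|\gamma|}(td)^{-1/2}$. Hence $V_d\ge0$ is supported in $0\le t\le3T$, and
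\begin{equation}\label{VdSmooth}
 \norm{\partial^\gamma V_d}_{L^1\cap L^\infty}\lesssim d^{-1/2-|\gamma|}Q .
\end{equation}

\begin{theorem}\label{Smoothing}
If $J$ is admissible with charge $Q$, then
$$
 \int_0^T\bigl(V_dU(t)f,U(t)f\bigr)\,dt\le Cd^{1/4}Q\norm f^2,
$$
where $C$ depends only on $T$ and an upper bound for $\norm\cA_*$.
\end{theorem}

Section \ref{Nonlinear} derives the assertions of Theorem \ref{GWP} about $\psi$ from these two theorems. After the preparations in section \ref{Prelim}, we prove Theorem \ref{Unitary} in section \ref{UnitarySec} and Theorem \ref{Smoothing} in sections \ref{PartI} and \ref{PartII}. Section \ref{Field} deals with the field, completing Theorem \ref{GWP} and proving Theorem \ref{Inflation}. Theorem \ref{Collapse} is proved in section \ref{CollapseSec}. Until then, implicit constants may depend on $T$ and on an upper bound for $\norm\cA_*$.

\section{From linear to nonlinear solutions}\label{Nonlinear}

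In this section we assume Theorems \ref{Unitary} and \ref{Smoothing}, and work with data in $\cD^{-3/4}$.

For an interval $I$, let $Y(I)$ consist of the restrictions to $I$ of the functions $z(t)=\int e^{i\lambda t}z_\lambda\,d\lambda$ with $\int\norm{z_\lambda}\,d\lambda<\infty$, normed by the infimum of the last integral. This norm is invariant under dilation and translation of time, and $H^{3/5}(I;L^2)\subset Y(I)\subset C(I;L^2)$. A \emph{mild solution} is a function $\psi=Uz$, with $z\in Y([0,T])$, such that
\begin{equation}\label{Mild}
 (z(t),f)=(\psi_0,f)+i\int_0^t\bigl((W-V[\psi])\psi,Uf\bigr)\,dt'\qquad\text{for all }f\in L^2 .
\end{equation}
The estimates below show that the integral converges absolutely.

\subsection{The Duhamel term}
For a Hermitian matrix function $H$, let $[H]_I$ be the infimum of the numbers $Q$ for which there is a matrix function $V$ with $-V\le H\le V$ and
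\begin{equation}\label{Size}
 \int_{I'}(VUf,Uf)\,dt\le Q|I'|^{1/3}\norm f^2\qquad\text{for all intervals $I'\subset I$ and all $f$}.
\end{equation}
By Minkowski's inequality, \eqref{Size} remains true with $f$ replaced by $z(t)$ and $\norm f$ by $\norm z_{Y(I)}$. Since $\sum_d\min(d^{1/4},|I'|d^{-1/2})\lesssim|I'|^{1/3}$, Theorem \ref{Smoothing} and \eqref{VdSmooth} give
\begin{equation}\label{Sizes}
 [W]_I\lesssim\norm W_{L^\infty},\qquad [V[J]]_I\lesssim Q,\qquad [V[Uz]]_I\lesssim\norm z_{Y([0,T])}^2,
\end{equation}
for $I\subset[0,T]$ and $J$ admissible with charge $Q$. The last bound follows from the second by Minkowski's inequality. Indeed, $\angles{V[\psi]y,y}^{1/2}$ is a seminorm in $\psi$, and the current of each $Uz_\lambda$ is admissible by Theorem \ref{Unitary}.

\begin{lemma}\label{Duhamel}
Let $I=[t_0,t_0+\delta]$, and define $Z(t)=\int_{t_0}^tU^*HUz\,dt'$ weakly. Then
$$
 \norm Z_{Y(I)}\lesssim\delta^{1/3}[H]_I\norm z_{Y(I)},\qquad
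 \norm Z_{H^{3/5}(I;L^2)}\le C_\delta[H]_I\norm z_{Y(I)} .
$$
\end{lemma}

\begin{proof}
Take $V,Q$ as in \eqref{Size}. Since $|\angles{Hy,y'}|^2\le\angles{Vy,y}\angles{Vy',y'}$,
\begin{equation}\label{Increment}
 \norm{Z(t')-Z(t)}^2\le Q|t'-t|^{1/3}\int_t^{t'}(VUz,Uz)\,dt''.
\end{equation}
Rescale $I$ to unit length and extend $Z$ by constants. Integrating \eqref{Increment} in $t$ gives
$$
 \int\norm{Z(t+h)-Z(t)}^2dt\lesssim|h|^{4/3}\delta^{2/3}Q^2\norm z_{Y(I)}^2 .
$$
As $Z$ vanishes at the left endpoint and $3/5<2/3$, both claims follow.
\end{proof}

\subsection{Uniqueness}
Suppose that two mild solutions $\psi=Uz$ and $\psi'=Uz'$ agree on $[0,t_0]$. Let $I=[t_0,t_0+\delta]$ and suppose $\eta=\norm{z-z'}_{Y(I)}>0$. By Cauchy-Schwarz,
$$
 \pm(V[\psi]-V[\psi'])\le\eta V[\psi+\psi']+\eta^{-1}V[\psi-\psi'].
$$
On $I$, the potential $V[\psi-\psi']$ is at most $V[Uz'']$ for any extension $z''$ of $(z-z')|_I$. So \eqref{Sizes} gives $[V[\psi]-V[\psi']]_I\le C\eta$. Subtracting the equations and using Lemma \ref{Duhamel}, we get $\eta\le C\delta^{1/3}\eta$, with $C$ independent of $t_0$. This is impossible for small $\delta$, and uniqueness follows in finitely many steps.

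\subsection{Existence and continuous dependence}
Take regular data converging in $\cD^{-3/4}$, with solutions $\psi_n=U_nz_n$ and potentials $W_n,V_n$. Their currents are admissible, so $[W_n-V_n]_{[0,T]}$, computed with $U_n$, is uniformly bounded. Each $z_n$ is Lipschitz, and Lemma \ref{Duhamel} gives
$$
 \norm{z_n}_{Y(I)}\le C\norm{\psi_n(0)}+C|I|^{1/3}\norm{z_n}_{Y(I)} .
$$
This bounds $z_n$ in $Y(I)$ on all intervals of a fixed small length, hence in $Y([0,T])$ by a partition of unity. By the lemma, $z_n$ is then bounded in $H^{3/5}([0,T];L^2)$.

Let $V_n^{>d}=\sum_{d'>d}V_{n,d'}$, and let $\psi_n^d$ solve the linear equation obtained from \eqref{Reduced} on replacing $V_n$ by $V_n^{>d}$, with the same initial value as $\psi_n$. It obeys the same bounds. Both spinors conserve charge, so Theorem \ref{Smoothing} gives
\begin{equation}\label{Tail}
 \norm{\psi_n(t)-\psi_n^d(t)}^2\le2\int_0^T\bigl|\bigl((V_n-V_n^{>d})\psi_n,\psi_n^d\bigr)\bigr|\,dt'\le Cd^{1/4}.
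\end{equation}
Along a subsequence the currents converge weakly as measures. Since $K_d\in C_c^\infty$, each $V_n^{>d}$ then converges pointwise and boundedly. The uniformly bounded operators $U_n^*(W_n-V_n^{>d})U_n$ therefore converge strongly for each $t$, and the Dyson series shows that $\psi_n^d$ converges in $C([0,T];L^2)$. By \eqref{Tail}, so does $\psi_n$.

The limit $\psi=Uz$ has $z\in H^{3/5}([0,T];L^2)$ and an admissible current. It solves \eqref{Reduced} in distributions, by \eqref{Strichartz}. It also satisfies \eqref{Mild}: the terms with $V^{>d}$ converge, and by Theorem \ref{Smoothing} the remainder is $O(d^{1/4})$, both for $\psi_n$ and for $\psi$. By uniqueness the whole sequence converges, and the limit depends only on the limit of the data. This proves that $\psi$ extends to a continuous map $\cD^{-3/4}\to C([0,T];L^2)$.

\section{Preliminaries}\label{Prelim}

\subsection{Function spaces}
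To a frequency $\Xi=(\tau,\xi)$ we attach
$$
 \omega=-\sgn(\tau)\frac\xi{|\xi|},\qquad \varrho=\xi\cdot\omega,\qquad h=\tau+\varrho .
$$
Thus $\xi=\varrho\omega$ and $|h|=||\tau|-|\xi||$. The symbol $\tau+\xi\cdot\bal$ of $\cL$ has absolute value $|h|\Pi(\omega)+(|\tau|+|\xi|)\Pi(-\omega)$. We define $u^-$ by $\widetilde{u^-}=\Pi(-\omega)\widetilde u$. Put
$$
 \norm u_{X^{s,b}}=\norm{\angles D^s\angles\cL^bu}=\norm{e^{it\bal\cdot D}u}_{H^b_tH^s_x},\qquad
 \mathcal X=\bigcap_{0<s<1/2}X^{-s,1/2-s}.
$$
Sharp cutoffs in time are bounded on $X^{s,b}$ for $|b|<1/2$, so they preserve $\mathcal X$.

For a pair $p=(n_p,l_p)$ of nonnegative integers, let $u_p$ be the Fourier restriction of $u$ to $2^{n_p}\le\angles\xi<2^{n_p+1}$, $2^{l_p}\le\angles h<2^{l_p+1}$. The relevant measure of frequency will be $j_p=n_p+l_p$. Set
$$
 e_p=\norm{u_p},\qquad b_p=2^{l_p/4}e_p,\qquad g_p=\norm{(1+|\cL|)^{1/2}u_p}.
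$$
Then
\begin{gather}
 \label{gLower} 2^{l_p/2}e_p+2^{n_p/2}\norm{u_p^-}\lesssim g_p,\\
 \label{gX} 2^{-2sj_p}g_p\lesssim\norm{u_p}_{X^{-s,1/2-s}}\lesssim2^{-sj_p}g_p .
\end{gather}

\subsection{A null form estimate}
A divergence-free free wave at frequency $N_0=2^{n_0}\ge1$ gives rise to two terms of the form
\begin{equation}\label{HalfWave}
 \mathcal B=\int_{|\xi_0|\sim N_0}e^{i(x\cdot\xi_0\mp t|\xi_0|)}a(\xi_0)\,\omega_0^\perp\cdot\bal\,d\xi_0,\qquad\Xi_0=(\mp|\xi_0|,\xi_0).
\end{equation}
The cancellation and the volume bounds in the next proof are standard; compare \cite{DFS2,Se}. What matters for us is the decay in $|j_p-j_q|$.

\begin{lemma}\label{Null}
We have
$$
 |(\mathcal Bu_p,v_q)|\lesssim N_0^{1/4}\norm a\,2^{-|j_p-j_q|/4}\bigl(b_p(u)g_q(v)+g_p(u)b_q(v)\bigr).
$$
The same holds with the absolute value inside the Fourier integral representing the left side.
\end{lemma}

\begin{proof}
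Let $\Xi_1$ and $\Xi_2=\Xi_0+\Xi_1$ be the frequencies of $u_p$ and $v_q$. Write $N_i\sim\angles{\xi_i}$ and $L_i\sim\angles{h_i}$ for their dyadic sizes, $\Lambda_i=N_iL_i$, $N_*=\min(N_0,N_1,N_2)$, $N_{ik}=\min(N_i,N_k)$ and $\theta_{ik}=|\omega_i-\omega_k|$. Minima and maxima of $L$ and $\Lambda$ are over $i=1,2$. Since $\varrho_2-\varrho_0-\varrho_1=h_2-h_1$,
\begin{equation}\label{Resonance}
 -\varrho_0\varrho_1\theta_{01}^2=\varrho_2^2-(\varrho_0+\varrho_1)^2=(h_2-h_1)(\varrho_0+\varrho_1+\varrho_2),
\end{equation}
and the last factor equals $\varrho_2-\tau_2+h_1$. This identity and its analogues for the other two pairs give
\begin{equation}\label{Angles}
 \theta_{ik}^2\lesssim L_{\max}/N_{ik}.
\end{equation}
Since $\Pi(\omega_0)(\omega_0^\perp\cdot\bal)\Pi(\omega_0)=0$, we have
\begin{equation}\label{Symbol}
 |\angles{\omega_0^\perp\cdot\bal\,z_1,z_2}|\le|\Pi(-\omega_0)z_1||z_2|+|z_1||\Pi(-\omega_0)z_2|,
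\end{equation}
and $|\Pi(-\omega_0)z_i|\lesssim(L_{\max}/N_*)^{1/2}|z_i|+|\Pi(-\omega_i)z_i|$. By \eqref{gLower}, it suffices to prove
\begin{equation}\label{Plain}
 \iint|a(\xi_0)||\widetilde u_p(\Xi_1)||\widetilde v_q(\Xi_2)|\,d\xi_0\,d\Xi_2\le C\norm a\norm{u_p}\norm{v_q}
\end{equation}
with $C^2\lesssim N_*(N_0L_{\min}\Lambda_{\min}/\Lambda_{\max})^{1/2}$.

Fix the sign of $\tau_1$. By Cauchy-Schwarz, $C^2$ is controlled by the supremum over $\Xi_2$ of the area of the set of possible $\xi_0$. We may confine $\xi_0$ to a square of side $O(N_*)$. This is automatic unless $N_*=N_2$, and then it follows by almost orthogonality between $a$ and $u_p$. As a function of $\xi_0$, $h_1$ has gradient $\omega_0-\omega_1$, and its level curves are conics. By the coarea formula, the region $\theta_{01}\ge\theta$ contributes
\begin{equation}\label{Transverse}
 C^2\lesssim N_*L_1/\theta .
\end{equation}
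In the region $\theta_{01}\le\theta$ we may also confine $\omega_0,\omega_1$ to an arc of length $O(\theta)$, so it contributes $C^2\lesssim N_*N_{01}\theta$. Optimizing in $\theta$, and using the symmetry between the indices $1$ and $2$,
\begin{equation}\label{Parallel}
 C^2\lesssim N_*\min_{i=1,2}(N_{0i}L_i)^{1/2}.
\end{equation}

We may assume $L_1\le L_2$. Suppose first that $L_2\lesssim L_1$ or $\Lambda_2\le\Lambda_1$. If $N_1\sim N_2$, then $\Lambda_1\sim\Lambda_2$. If not, then $N_0\sim\max(N_1,N_2)$ and $\Lambda_{\max}\lesssim N_0L_1$. In both cases \eqref{Parallel} suffices. Suppose finally that $L_2\gg L_1$ and $\Lambda_2>\Lambda_1$. Then $|h_2-h_1|\sim L_2$ and $|\varrho_2-\tau_2+h_1|\sim|\tau_2|+|\xi_2|\gtrsim N_2$. So $\theta_{01}^2\gtrsim\Lambda_2/(N_0N_1)$ by \eqref{Resonance}, and \eqref{Transverse} gives the claim.
\end{proof}

For a free potential, let $c_n$ be the $\norm\cdot_*$-norm of its part at frequency $2^n$, so that $\sum c_n^2\lesssim1$. Call $(p,q)$ \emph{balanced} if $|n_p-n_q|\le5$. Only $n_0\le n_p+O(1)$ contribute to a balanced pair, and only $n_0=\max(n_p,n_q)+O(1)$ to an unbalanced one. Summing over these $n_0$ gives
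\begin{equation}\label{Kappa}
 |(\cA u_p,v_q)|\lesssim\kappa_{pq}\bigl(b_p(u)g_q(v)+g_p(u)b_q(v)\bigr),\qquad
 \kappa_{pq}=2^{-|j_p-j_q|/4}\sum_{n_0}c_{n_0}.
\end{equation}
The sum is $O(\angles{j_p}^{1/2})$ for balanced pairs and $O(1)$ otherwise.

\section{Construction of the linear flow}\label{UnitarySec}

Following Howland \cite{Ho}, we regard $\LA$ as an operator on $L^2(\R^{1+2})$. Let
$$
 \cG=\{u\in L^2\cap\mathcal X:\LA u\in L^2\},\qquad\norm u_\cG=\norm u+\norm{\LA u}.
$$
If $\cA$ is regular, then $\cG=X^{0,1}$ and $\LA$ is self-adjoint on this domain.

\subsection{A priori estimates}
Let $u\in\cG$, $\Gamma\ge1$ and $H=(\LA\pm i\Gamma)u$. Put $f_p=\norm{H_p}$, and replace $1+|\cL|$ by $\Gamma+|\cL|$ in the definition of $g_p$. We take $\Gamma=1$ except in Lemma \ref{Resolvent}. Pair the equation with $(\sgn\cL\pm i)u_p$ and take real parts. By \eqref{Kappa},
\begin{equation}\label{Star}
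 g_p^2\lesssim e_pf_p+\sum_q\kappa_{pq}(b_qg_p+b_pg_q).
\end{equation}

Let $e_j,f_j,g_j$ be the $\ell^2$ norms, and $b_j$ the $\ell^1$ norm, over the $j+1$ indices $p$ with $j_p=j$. From $b_p\lesssim\min(2^{l_p/4}e_j,2^{-l_p/4}g_j)$ we get
\begin{equation}\label{bj}
 b_j\lesssim(e_jg_j)^{1/2}\le\Gamma^{-1/4}g_j .
\end{equation}
Given $p$ and $j_q$, only $O(1)$ indices $q$ form a balanced pair with $p$. For unbalanced pairs we use $\sum_{j_p=j}g_p\lesssim\angles j^{1/2}g_j$. So \eqref{Star} implies
\begin{equation}\label{StarSum}
 g_j^2\lesssim e_jf_j+\angles j^{1/2}\sum_{j'}2^{-|j-j'|/5}(b_{j'}g_j+b_jg_{j'}).
\end{equation}

\begin{lemma}\label{Apriori}
For $u\in\cG$ we have $\sum_j\angles j^{-2}g_j^2\lesssim\norm u_\cG^2$. Hence $\norm u_{X^{-s,1/2-s}}\lesssim_s\norm u_\cG$ for $0<s<1/2$.
\end{lemma}

\begin{proof}
Let $w_j=\angles j^{-1}\min(1,2^{(k-j)/8})$. Then $S^2=\sum w_j^2g_j^2$ is finite, by \eqref{gX}. Note that $w_j^2\angles j^{1/2}\le w_j^{3/2}$ and $w_j\lesssim\angles{j-j'}2^{|j-j'|/8}w_{j'}$. By \eqref{bj}, $\sum w_jb_j^2\lesssim\norm uS$. Multiplying \eqref{StarSum} by $w_j^2$ and summing, we get
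$$
 S^2\lesssim\norm u\norm H+\norm u^{1/2}S^{3/2}.
$$
Thus $S\lesssim\norm u_\cG$. Let $k\to\infty$, and use \eqref{gX} for the last claim.
\end{proof}

We also record a bound of Combes-Thomas type \cite{CT}, needed in section \ref{PartII}. From now on $H^{-1}$ means $H^{-1}(\R^{1+2})$.

\begin{lemma}\label{Resolvent}
Let $\cA$ be regular, $R\ge2$, and $\Gamma\ge C\log^2R$ with $C$ large. Then
$$
 \norm{(\LA\pm i\Gamma)^{-1}\Proj_{|\Xi|>R}}_{L^2\to H^{-1}}\lesssim R^{-1/16}.
$$
\end{lemma}

\begin{proof}
Let $H=\Proj_{|\Xi|>R}H$ have norm one. Then $\norm u\le1$, and $f_j=0$ unless $2^j\gtrsim R$. Let $S=\sup_j2^{-j/8}g_j$. In \eqref{StarSum}, use $b\lesssim\Gamma^{-1/4}g$ when $2^j\le R$ and $b\lesssim g^{1/2}$ otherwise. This gives
$$
 S^2\lesssim R^{-1/4}+\Gamma^{-1/4}(\log R)^{1/2}S^2+R^{-1/32}S^{3/2},
$$
so $S\lesssim R^{-1/16}$. Finally, $\angles\Xi\gtrsim2^{j_p/2}$ on the support of $\widetilde u_p$, so $\norm u_{H^{-1}}\lesssim S$.
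\end{proof}

\subsection{No charge escapes to infinite frequency}
As in the commutator arguments of \cite{DL,CET}, we estimate the flux through a frequency cutoff. In our case it need only vanish along a well chosen sequence of cutoffs.

\begin{lemma}\label{Symmetric}
$\im(\LA u,u)=0$ for all $u\in\cG$.
\end{lemma}

\begin{proof}
Normalize $\norm u_\cG=1$. For large $k$ put $r=\lceil100\log_2k\rceil$. The sequence $x_j=c_j^2+e_j^2+f_j^2+\angles j^{-2}g_j^2$ is summable, hence so is $r^{-1}\sum_{|j-k|\le10r}x_j$ as a sequence in $k$. But $\sum1/(k\log k)=\infty$. So, given $0<\varepsilon<1$, there are arbitrarily large $k$ with
\begin{equation}\label{Window}
 \sum_{|j-k|\le10r}x_j\le\varepsilon^2/k .
\end{equation}
Fix such a $k$. Call a pair with $\min(j_p,j_q)\le2k$ \emph{negligible} if $|j_p-j_q|>r$ or $\min(l_p,l_q)>r$. Since $g_p\lesssim\angles{j_p}$ and $b_p\lesssim2^{-l_p/4}g_p$, the sum of $\kappa_{pq}(b_qg_p+b_pg_q)$ over all negligible pairs is $O(k^62^{-r/4})=O(k^{-19})$. If $|j_p-k|\le5r$ and $(p,q)$ is not negligible, then $j_q$ and $\max(n_p,n_q)$ are within $7r$ of $k$. If the pair is also unbalanced, \eqref{Window} therefore gives
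\begin{equation}\label{SmallKappa}
 \kappa_{pq}\lesssim k^{-1/2}2^{-|j_p-j_q|/4}.
\end{equation}

\emph{Step 1: summation over modulations.} Let $B_l$ be the $\ell^2$ norm of $b_p$ over $l_p=l$, $|j_p-k|\le10r$. Let $G_l$ be the $\ell^2$ norm of $g_p$ over $l_p=l$, $|j_p-k|\le5r$. Both vanish for $l>2k$. We claim that
\begin{equation}\label{BG}
 \sum_lB_l\lesssim\varepsilon,\qquad\sum_lG_l\lesssim k^{1/2}.
\end{equation}
By \eqref{Window}, $B_l\lesssim\varepsilon\min(2^{l/4}k^{-1/2},2^{-l/4}k^{1/2})$. This gives the first bound, and also $\sum B_l^{1/2}\lesssim1$. For $|j_p-k|\le5r$, \eqref{Star} implies
$$
 g_p\lesssim{\sum_q}'\kappa_{pq}b_q+b_p^{1/2}\Bigl(f_p+{\sum_q}'\kappa_{pq}g_q\Bigr)^{1/2}+k^{-9},
$$
where the prime excludes negligible pairs. As in \eqref{StarSum}, the expression in parentheses is at most $f_{j_p}+Ck^{1/2}\sum_{|j'-k|\le6r}2^{-|j_p-j'|/4}g_{j'}$, whose $\ell^2$ norm in $j_p$ is $O(k)$. Separating balanced and unbalanced pairs in the first sum, we find
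$$
 G_l\lesssim k^{1/2}\sum_{l'}2^{-|l-l'|/4}B_{l'}+k^{-1/2}\sum_{l'}B_{l'}+(kB_l)^{1/2}+k^{-8}.
$$
Summing over $l\le2k$ proves \eqref{BG}.

\emph{Step 2: the cutoff.} Take a real $\chi\in C_c^\infty(|\xi|<2)$ equal to $1$ for $|\xi|\le1$. Define a scalar multiplier $m$ by
$$
 mu_p=\begin{cases}\chi(2^{-k}D)u_p&\text{if }l_p\le3r,\\ \one_{j_p\le k}\,u_p&\text{if }l_p>3r.\end{cases}
$$
Its symbol is $1$ where $j_p<k$ and $0$ where $j_p>k+3r+2$. In particular $\cA mu\in L^2$. Since $m$ commutes with $\cL$,
$$
 2|\im(\LA u,mu)|\le\sum_{p,q}|([m,\cA]u_p,u_q)| .
$$
A pair which contributes and is not negligible has $j_p$ and $j_q$ within $5r$ of $k$. If it is unbalanced, \eqref{SmallKappa} holds. If it is balanced, then $l_p,l_q\le3r$, and the commutator inserts the factor $\chi(2^{-k}\xi_2)-\chi(2^{-k}\xi_1)$. This factor is $O(2^{n_0-k})$, and it vanishes unless $n_0\le k+O(1)$. Since $\sum_{n_0\le k+O(1)}2^{n_0-k}c_{n_0}\lesssim k^{-1/2}$, we may again replace $\kappa_{pq}$ by the right side of \eqref{SmallKappa}. Therefore
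$$
 |\im(\LA u,mu)|\lesssim k^{-19}+k^{-1/2}\sum_lB_l\sum_lG_l\lesssim k^{-19}+\varepsilon .
$$
As $k\to\infty$, $mu\to u$ in $L^2$. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Unitary}}
Consider weakly continuous solutions $u\colon\R\to L^2$ of $\LA u=0$ such that $\chi(t)u\in\mathcal X$ for all $\chi\in C_c^\infty(\R)$. Such a solution is determined by $u(t_0)$. Indeed, if $u(t_0)=0$, then $w=\one_{\pm(t-t_0)>0}u$ is a solution of the same kind. Lemma \ref{Symmetric} applied to $\chi w$ gives $\int\chi\chi'\norm{w(t)}^2dt=0$ for all real $\chi$. So $\norm{w(t)}$ is almost everywhere constant, hence zero.

Let $u_n$ solve $\cL_{\cA_n}u_n=0$, $u_n(t_0)=f$. Then $\norm{u_n(t)}=\norm f$, and $\partial_tu_n$ is bounded in $H^{-2}(\R^2)$. So a subsequence converges weakly in $L^2$, locally uniformly in $t$. By Lemma \ref{Apriori}, the limit is a solution of the above kind. By uniqueness, the whole sequence converges, and the limit $U(t,t_0)f$ does not depend on the choice of $\cA_n$. The operators $U(t,t_0)$ are contractions, and $U(t_0,t)U(t,t_0)=I$ by uniqueness, so they are unitary. Since norms are preserved, weak continuity and weak convergence improve to strong ones for $U(t)=U(t,0)$. The same follows for the adjoints, by unitarity. \qed

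\section{Proof of the smoothing estimate, Part I}\label{PartI}

Normalize $Q=1$. In this section we treat free spinors. Put
$$
 k_d(\zeta)=\one_{\zeta>0}\,d^{-1/2}\min(1,d/\zeta).
$$
Use \eqref{Flux} for the part of $k_d$ on $\zeta\le1$, and $k_d\le d^{1/2}$ for the rest. This gives, for all $\zeta$ and $\omega$,
\begin{equation}\label{kFlux}
 \int_0^T\!\!\int k_d(\zeta-t+\omega\cdot x)(\rho-\omega\cdot\mathbf J)\,dx\,dt\lesssim d^{1/2}\log(2+1/d)\lesssim d^{1/3}.
\end{equation}

\subsection{Light rays}
Let $v_{d,\omega}=K_d*(\one_{[0,T]}(\rho-\omega\cdot\mathbf J))$, so that $\Pi(\omega)V_d\Pi(\omega)=v_{d,\omega}\Pi(\omega)$. Along a line of direction $(1,\omega)$, the quantity $\zeta=t-\omega\cdot x$ is constant, and $q=t^2-|x|^2$ has derivative $2\zeta$. On the support of $K_d$ we have $\zeta>0$ and $0<q\lesssim d$, and $K_d\lesssim\min((td)^{-1/2},q^{-1/2})$. So the integral of $K_d$ over the line is $O(k_d(\zeta))$. By \eqref{kFlux},
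\begin{equation}\label{Ray}
 \int_\R v_{d,\omega}(t,x+t\omega)\,dt\lesssim d^{1/3}\qquad\text{for all }x,\omega .
\end{equation}

\subsection{Free spinors}
To get the same bound for waves we use the translation representation of Lax and Phillips \cite{LP}. For $h\in C_c^\infty(\R\times\mathbb S^1)$ put
$$
 \mathcal Ph(t,x)=\int_{\mathbb S^1}(\partial^{1/2}h)(t-\omega\cdot x,\omega)\,d\omega,\qquad
 \partial^{1/2}h(\zeta)=\int_0^\infty r^{-1/2}h'(\zeta+r)\,dr .
$$
The symbol of $\partial^{1/2}$ at frequency $\varrho$ has modulus $\sqrt{\pi|\varrho|}$. By Plancherel's theorem in polar coordinates, $\norm{\mathcal Ph(t)}\lesssim\norm h_{L^2}$, so $\mathcal P$ extends to $L^2$. The solution of $\cL u=0$, $u(0)=f$, is
$$
 u=(2\pi)^{-2}\int_{\mathbb S^1}\int_\R e^{i\varrho(\omega\cdot x-t)}\Pi(\omega)\widehat f(\varrho\omega)\,|\varrho|\,d\varrho\,d\omega .
$$
Thus $u=\mathcal Ph$, with $h=\Pi(\omega)h$ and $\norm h_{L^2}\sim\norm f$.

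\begin{lemma}\label{Cone}
$\displaystyle\int K_d|\mathcal Ph|^2\,dx\,dt\lesssim\iint k_d(\zeta)|h(\zeta,\omega)|^2\,d\zeta\,d\omega$.
\end{lemma}

\begin{proof}
We first show that for $h\in C_c^\infty((0,\infty)\times\mathbb S^1)$,
\begin{equation}\label{Trace}
 \int|\mathcal Ph(|x|,x)|^2\frac{dx}{|x|}\le2\pi^2\iint|h|^2\,\frac{d\zeta}\zeta\,d\omega .
\end{equation}
It suffices to consider one angular mode $h(\zeta)e^{in\theta}$. The radial factor of the trace is then $w(r)=\int_0^{2\pi}(\partial^{1/2}h)(r-r\cos\theta)e^{in\theta}d\theta$. Write $\mathcal Mw(z)=\int_0^\infty r^{z-1}w(r)\,dr$. For $0<\re z<1/2$ we have the beta integrals
\begin{align*}
 \mathcal M(\partial^{1/2}h)(z)&=-\sqrt\pi\,\frac{\Gamma(z)}{\Gamma(z-\frac12)}\,\mathcal Mh(z-\tfrac12),\\
 \int_0^{2\pi}(1-\cos\theta)^{-z}e^{in\theta}d\theta&=2^{1-z}\sqrt\pi\,\frac{\Gamma(\frac12-z)\Gamma(|n|+z)}{\Gamma(z)\Gamma(|n|+1-z)} .
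\end{align*}
Their product is
$$
 \mathcal Mw(z)=2^{1-z}\pi\,\frac{\Gamma(\frac32-z)\,\Gamma(|n|+z)}{\Gamma(\frac12+z)\,\Gamma(|n|+1-z)}\,\mathcal Mh(z-\tfrac12).
$$
The multiplier grows at most polynomially, and has modulus $\sqrt2\pi$ on $\re z=1/2$, while $\mathcal Mh$ decreases rapidly. Letting $\re z\uparrow1/2$ in Plancherel's formula for $\mathcal M$ gives \eqref{Trace}.

Now split a general $h$ into its parts on $\zeta\le0$, $0<\zeta\le2d$ and $\zeta>2d$. The first gives a wave which vanishes for $t>|x|$. For the second we use $\int\norm{K_d(t)}_{L^\infty}dt\lesssim d^{-1/2}$. For the third we use $K_d\lesssim d^{-1/2}|x|^{-1}$, apply a translate of \eqref{Trace} on each cone $t-|x|=c$, and integrate over $0<c<d$.
\end{proof}

\begin{lemma}\label{Free}
If $\cL u=0$, then $(V_du,u)\lesssim d^{1/3}\norm{u(0)}^2$, the pairing being over space-time. For any $u\in L^2(\R^{1+2})$ we have $(V_du_p,u_p)\lesssim d^{1/3}g_p^2$.
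\end{lemma}

\begin{proof}
Write $u=\mathcal Ph$. For each source point $X'\in[0,T]\times\R^2$ let $S=(\rho-\mathbf J\cdot\bal)(X')\ge0$. Apply Lemma \ref{Cone}, translated by $X'$, to $S^{1/2}h$. Since $h=\Pi(\omega)h$, we have $|S^{1/2}h|^2=(\rho-\omega\cdot\mathbf J)(X')|h|^2$. Integrating in $X'$ and using \eqref{kFlux} proves the first claim.

On each of $u_p^-$ and $u_p-u_p^-$, the weight $\angles\cL$ is comparable to a constant. By Cauchy-Schwarz, $u_p$ is therefore a superposition $\int e^{i\lambda t}e^{-it\bal\cdot D}f_\lambda\,d\lambda$ with $\int\norm{f_\lambda}d\lambda\lesssim g_p$. The second claim follows by Minkowski's inequality.
\end{proof}

\section{Proof of the smoothing estimate, Part II}\label{PartII}

By Theorem \ref{Unitary} and \eqref{VdSmooth}, we may assume that $\cA$ is regular and $d$ is small. Lemmas \ref{Apriori} and \ref{Free} handle frequencies up to any fixed power of $1/d$. At higher frequencies we show that the free field hardly changes the direction of propagation, so that \eqref{Ray} can be used.

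\subsection{A commutator estimate}
One interaction is not controlled by the $X^{s,b}$ norms, and for it we need the norm
$$
 \norm u_\Phi=\sup_{\omega\in\mathbb S^1}\bigl\Vert\angles{\tau+\xi\cdot\omega}^{-2}\angles\xi^{-12/25}\,\Pi(-\omega)\widetilde u\bigr\Vert_{L^1_\xi L^2_\tau}.
$$

\begin{lemma}\label{PhiLemma}
If $u\in\cG$ is supported in $|t|\le5T$, then $\norm u_\Phi\lesssim\norm u_\cG$.
\end{lemma}

\begin{proof}
Let $\norm u_\cG=1$ and $H=\LA u$. After a rotation we may take $\omega=(1,0)$ and use the basis \eqref{Basis}. With $k_\pm=\tau\pm\xi_1$, the equation reads
\begin{align}
 \label{Row1} k_+\widetilde u_1+\xi_2\widetilde u_2&=\widetilde H_1+\widetilde w,\qquad w=A_1u_1+A_2u_2,\\
 \label{Row2} k_-\widetilde u_2+\xi_2\widetilde u_1&=\widetilde H_2+O(1),
\end{align}
where in \eqref{Row2} we used $\norm{\cA u}_{L^1}\lesssim1$. We have to estimate $\widetilde u_2$.

Put $\zeta=t-x^1$. The identity
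\begin{equation}\label{Div}
 \partial_\mu\angles{\bal^\mu u,u}=-2\im\angles{\LA u,u}
\end{equation}
shows that $u_2$ is bounded in $L^2$ on each plane $\zeta=\text{const}$. On the same planes, $\Proj_{|\xi|>\mu}A_1$ has $L^2$ norm $O(\mu^{-1/4})$. Indeed, $\widehat A_1$ contains the factor $\xi_2/|\xi|$, and the injective map $\xi\mapsto(\xi_1\mp|\xi|,\xi_2)$ has Jacobian $1\mp\xi_1/|\xi|\ge\xi_2^2/(2|\xi|^2)$. Splitting $\mathbf A$ at frequency $\mu\ge1$, we obtain $w=w'+w''$ with
$$
 \norm{w'}\lesssim\mu^{3/4},\qquad\norm{w''}_{L^2_\zeta L^1}\lesssim\mu^{-1/4}.
$$
The second bound controls $\widetilde{w''}$ in $L^\infty_{k_+,\xi_2}L^2_{k_-}$. Taking $\mu=q^{1/2}$, we get $\norm{\angles{k_+}^{-1}\widetilde w}_{L^2(|\xi_2|\sim q)}\lesssim q^{3/8}$ for $q\ge1$. By \eqref{Row1},
$$
 \norm{\angles{k_+}^{-1}\widetilde u_2}_{L^2(|\xi_2|\sim q)}\lesssim q^{-5/8}.
$$

Now consider the $L^1_\xi L^2_\tau$ norm of $\angles{k_+}^{-2}\widetilde u_2$ on $\angles\xi\sim R$. The region $|\xi_2|\ge R^{1/4}$ contributes at most a constant times the dyadic sum $\sum_{q\ge R^{1/4}}(Rq)^{1/2}q^{-5/8}\lesssim R^{15/32}$. The remaining region has area $O(R^{5/4})$, and there $R\lesssim\angles{k_+}\angles{k_-}$. So \eqref{Row2} gives
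$$
 \angles{k_+}^{-2}|\widetilde u_2|\lesssim R^{-1}\angles{k_+}^{-1}\bigl(R^{1/4}|\widetilde u|+|\widetilde H|+1\bigr),
$$
and this region contributes $O(R^{1/4})$. Since $15/32<12/25$, we can sum over dyadic $R$.
\end{proof}

Fix a sufficiently small absolute constant $\varepsilon>0$, put $s=\varepsilon^2$, and define
$$
 \norm u_Z=\norm u+\norm u_\Phi+\norm u_{X^{-s,1/2-s}}.
$$
Bounded scalar Fourier multipliers are bounded on $Z$. Translation by $\Xi$ in frequency has norm $O(\angles\Xi^3)$ on $Z$.

\begin{lemma}\label{Commutator}
There is an absolute $c>0$ with the following property. Let $m$ be a scalar multiplier whose symbol $m(\Xi)$ is even, homogeneous of degree zero, and has $C^1$ norm at most one on the unit sphere. If $\norm u_Z,\norm v_Z\le1$, then
$$
 |([m,\cA]u,v)|\lesssim\norm u_{H^{-1}}^c .
$$
\end{lemma}

\begin{proof}
We use the notation of the proof of Lemma \ref{Null}. By Cauchy-Schwarz in $(\xi_0,\tau_2)$, the integral in \eqref{Plain} is at most a constant times
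\begin{equation}\label{Trivial}
 \norm a\norm{u_p}\norm{\widetilde v_q}_{L^1_\xi L^2_\tau}\lesssim N_2\norm a\norm{u_p}\norm{v_q}.
\end{equation}
So the pairs with $\max(j_p,j_q)\le k$ contribute $O(2^{3k}\norm u_{H^{-1}})$. By optimizing in $k$, it suffices to show that for large $\lambda=\Lambda_{\max}$,
\begin{equation}\label{Gain}
 |([m,\cA]u_p,v_q)|\lesssim\lambda^{-\varepsilon/8}.
\end{equation}
By symmetry we may assume $N_2\le N_1$. We write $\lessapprox$ and $\approx$ for bounds up to factors $\lambda^{O(\varepsilon)}$.

By \eqref{Kappa} and \eqref{gX}, the left side of \eqref{Gain} is at most a constant times
$$
 \lambda^{5s}L_{\min}^{-1/4}(\Lambda_{\min}/\Lambda_{\max})^{1/4}\sup|m(\Xi_1)-m(\Xi_2)| .
$$
Since $m(\Xi_i)=m(-1+h_i/\varrho_i,\omega_i)$, \eqref{Angles} shows that the supremum is $O((L_{\max}/N_2)^{1/2})$. So \eqref{Gain} holds unless
$$
 L_{\min}\le\lambda^\varepsilon,\qquad\Lambda_{\min}\ge\lambda^{1-\varepsilon},\qquad N_2\le\lambda^\varepsilon L_{\max}.
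$$
In that case $L_1\approx1$, $N_0\sim N_1\approx N_2L_2\approx\lambda$ and $N_2\lessapprox L_2$. Now \eqref{Trivial} gives the bound $\lambda^{-1/4}N_2L_2^{-1/2}\approx(N_2\lambda^{-1/2})^{3/2}$, up to $\lambda^{O(\varepsilon)}$. We are left with
$$
 L_1\approx1,\qquad N_0\sim N_1\approx\lambda,\qquad N_2\approx L_2\approx\lambda^{1/2}.
$$

Here we discard the cancellation in the commutator. By \eqref{Resonance}, $\theta_{01}\lessapprox\lambda^{-1/2}$. Divide $\omega_0$ into arcs of length $\lambda^{-1/2}$, and restrict $\omega_1$ to the corresponding enlarged arcs, whose overlap is $\lessapprox1$. If $\omega$ is the center of an arc, then $|\tau_i+\xi_i\cdot\omega|\lessapprox1$ for $i=0,1$, and hence for $i=2$. The right side of \eqref{Symbol} is
$$
 \lessapprox|z_1||\Pi(-\omega)z_2|+\bigl(\lambda^{-1/2}|z_1|+|\Pi(-\omega_1)z_1|\bigr)|z_2| .
$$
We have $\norm{\Pi(-\omega)\widetilde v_q}_{L^1_\xi L^2_\tau}\lessapprox N_2^{12/25}$ on the relevant region, and $\norm{u_p^-}\lessapprox\lambda^{-1/2}$. Apply \eqref{Trivial}, and sum over the arcs by Cauchy-Schwarz in $a$ and $u_p$. The result is
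$$
 \lessapprox\lambda^{-1/4}\bigl(N_2^{12/25}+\lambda^{-1/2}N_2\bigr)\approx\lambda^{-1/100}.
$$
This proves \eqref{Gain} if $\varepsilon$ is small enough.
\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{High}
There is an absolute constant $C_0$ such that $(V_du,u)\lesssim d^{1/3}$ whenever $u$ is supported in $|t|\le5T$, $\norm u_\cG\le1$ and $\norm u_{H^{-1}}\le d^{C_0}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{Apriori} and \ref{PhiLemma}, $\norm u_Z\lesssim1$. We write $\mathcal E$ for any quantity which is $O(d^{-C}\norm u_{H^{-1}}^c)$ with absolute $C,c>0$. All such terms are $O(d)$ once $C_0$ is large.

Choose $O(d^{-3})$ directions $\omega$, and real, even, smooth symbols of degree zero with $m_*^2+\sum_\omega m_\omega^2=1$ and $C^1$ norms $O(d^{-3})$ on the sphere. We require that $m_\omega$ be supported within an angle $O(d^3)$ of the line $\R(-1,\omega)$, and that $|h|\gtrsim d^3|\Xi|$ on the support of $m_*$. Put $u^\omega=m_\omega u$. The $X^{-s,1/2-s}$ bound shows that $m_*u$ and $u^-$ are $O(d^{-2})$ in $H^{1/4}(\R^{1+2})$. By interpolation with $H^{-1}$,
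\begin{equation}\label{Polarized}
 \norm{m_*u}=\mathcal E,\qquad\norm{\Pi(-\omega)u^\omega}\lesssim d^3\norm{u^\omega}+\mathcal E .
\end{equation}
Each of the symbols satisfies $|m(\Xi)-m(\Xi')|\lesssim d^{-3}\angles{\Xi-\Xi'}/\angles{\Xi'}$. So $\norm{[m,V_d]u}=\mathcal E$ by \eqref{VdSmooth}, and
\begin{equation}\label{Diagonal}
 (V_du,u)=\sum_\omega(V_du^\omega,u^\omega)+\mathcal E=\sum_\omega\int v_{d,\omega}|u^\omega|^2\,dx\,dt+O(d)+\mathcal E .
\end{equation}

Take a real $\chi\in C_c^\infty((-5T,5T))$ equal to $1$ on $[0,3T]$, and put
$$
 w_\omega(t,x)=\chi(t)\int_0^\infty v_{d,\omega}(t-r,x-r\omega)\,dr .
$$
By \eqref{Ray}, $w_\omega=O(d^{1/3})$ and $(\partial_t+\omega\cdot\nabla)w_\omega=v_{d,\omega}+O(d^{1/3})$. Also, $w_\omega$ satisfies the bounds \eqref{VdSmooth}, so $\norm{w_\omega u^\omega}_Z\lesssim d^{-C}$. Multiply \eqref{Div} for $u^\omega$ by $w_\omega$ and integrate:
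$$
 \int\partial_\mu w_\omega\,\angles{\bal^\mu u^\omega,u^\omega}\,dx\,dt
 =2\im(m_\omega\LA u,w_\omega u^\omega)+2\im([m_\omega,\cA]u,w_\omega u^\omega).
$$
Now sum over $\omega$. By \eqref{Polarized}, the left side gives the last sum in \eqref{Diagonal}, up to $O(d^{1/3})+\mathcal E$. The first term on the right gives $O(d^{1/3})$, by Cauchy-Schwarz. The second gives $\mathcal E$, by Lemma \ref{Commutator}.
\end{proof}

\subsection{Proof of Theorem \ref{Smoothing}}
Let $\norm f=1$ and $u=\chi Uf$, with $\chi$ as in the last proof. Put $R=d^{-16C_0}$ and $\Gamma=C\log^2R$, with $C$ large. Then $H=(\LA+i\Gamma)u$ has norm $O(\Gamma)$. Split $u=u'+u''$, where
$$
 u'=(\LA+i\Gamma)^{-1}\Proj_{|\Xi|\le R}H,\qquad u''=(\LA+i\Gamma)^{-1}\Proj_{|\Xi|>R}H .
$$
Both parts are $O(\Gamma)$ in $\cG$. By Lemma \ref{Resolvent}, $\norm{u''}_{H^{-1}}\lesssim\Gamma d^{C_0}$. Lemma \ref{High}, applied to a multiple of $\chi u''$, gives $(V_du'',u'')\lesssim\Gamma^2d^{1/3}$.

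The dual of Lemma \ref{Resolvent}, with $R^{32}$ in place of $R$, gives $\norm{\Proj_{|\Xi|>R^{32}}u'}\lesssim\Gamma/R$. This part of $u'$ is harmless by \eqref{VdSmooth}. The rest consists of $O(\log^2R)$ pieces, each with $g_p\lesssim\Gamma\log R$ by Lemma \ref{Apriori}, and to these we apply Lemma \ref{Free}. Since $(V_du,u)^{1/2}$ is a seminorm, we conclude that $(V_du,u)\lesssim d^{1/3}\log^{10}(1/d)\lesssim d^{1/4}$. \qed

\section{Estimates for the electromagnetic field}\label{Field}

Let $e=\widehat{\Edf}\cdot\xi^\perp/|\xi|$. Maxwell's equations give
$$
 (\partial_t\pm i|\xi|)(e\pm\widehat B)=-\widehat{\mathbf J}\cdot\xi^\perp/|\xi| .
$$
So $F$ is the sum of a free solution, which depends continuously on $F_0$ in $C([0,T];\cF^\sigma)$, and a part $F^{\mathrm{inh}}$ with
\begin{equation}\label{Radiation}
 |\widehat{F^{\mathrm{inh}}}|\sim|R_+|+|R_-|,\qquad
 R_\pm(t,\xi)=\int_0^te^{\pm it'|\xi|}\,\widehat{\mathbf J}(t',\xi)\cdot\frac{\xi^\perp}{|\xi|}\,dt'.
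\end{equation}
Note that $|R_-(t,\xi)|=|R_+(t,-\xi)|$.

\subsection{End of the proof of Theorem \ref{GWP}}
Take regular data converging in $\cD^\sigma$. By section \ref{Nonlinear}, the currents converge in $C([0,T];L^1)$. Hence $R_\pm$ converge uniformly, and $F^{\mathrm{inh}}$ converges in $C([0,T];\cF^{-2})$. By interpolation, it suffices to bound $F^{\mathrm{inh}}$ uniformly in $L^\infty H^{\sigma'}$ for some $\sigma'>\sigma$.

\emph{The case $\sigma<-1/2$.} The function $\varrho\mapsto R_+(t,\varrho\omega)$ is the Fourier transform, evaluated at $-\varrho$, of
$$
 r_\omega(\zeta)=\int_0^t\!\!\int\delta(t'-\omega\cdot x-\zeta)\,\mathbf J\cdot\omega^\perp\,dx\,dt'.
$$
Since $|\mathbf J\cdot\omega^\perp|^2\le2\rho(\rho-\omega\cdot\mathbf J)$, Cauchy-Schwarz and \eqref{Flux} give $\int|r_\omega|^2d\zeta\le2tQ^2$. By Plancherel's theorem, $\int|R_+|^2|\xi|^{-1}d\xi\lesssim tQ^2$. So we can take $\sigma'=-1/2$.

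\emph{The case $\sigma\ge-1/2$.} Let $\mathcal B$ be as in \eqref{HalfWave}, with $\norm a=1$. By Lemma \ref{Null} and Schur's test, the form $(\mathcal Bu,v)$ has norm $O(\angles{n_0}N_0^{1/4})$ on $X^{0,1/2}$. It has norm $O(N_0)$ on $L^2$. Interpolating, for $b=1/2-\varepsilon$ and $0<\varepsilon\le1/10$,
\begin{equation}\label{BelowHalf}
 |(\mathcal Bu,v)|\lesssim_\varepsilon N_0^{1/4+2\varepsilon}\norm u_{X^{0,b}}\norm v_{X^{0,b}} .
\end{equation}
The free wave $\mathbf A$ is now bounded in $H^{1/2}$, so $\cA$ maps $X^{0,b}$ to $X^{0,-b}$.

Write Duhamel's formula for $z=e^{it\bal\cdot D}\psi$. The term coming from $(W-V)\psi$ is bounded in $H^{3/5}([0,T];L^2)$, by the proof of Lemma \ref{Duhamel}. Here we use Theorem \ref{Smoothing} with $\cA=0$ for the test function, and the bound for $\int_0^T(V\psi,\psi)\,dt$ which follows from section \ref{Nonlinear}. Therefore, with all norms taken over $[0,T]$,
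$$
 \norm z_{H^{1-b}L^2}\le C+C\norm z_{H^bL^2}\le C'+\tfrac12\norm z_{H^{1-b}L^2},
$$
where the last step uses interpolation and conservation of charge. It follows that $\one_{[0,t]}\psi$ is bounded in $X^{0,b}$, uniformly in $t\le T$. By \eqref{BelowHalf} and duality, $\norm{R_\pm(t)}_{L^2(|\xi|\sim N_0)}\le CN_0^{1/4+2\varepsilon}$. So any $\sigma'<-1/4$ is allowed. \qed

\subsection{Proof of Theorem \ref{Inflation}}
Let $f\in C_c^\infty$ with $\norm f^2=Q$. Consider the solution with $F_0=0$ and $\psi_0=e^{i\lambda x^1}(f,0)$, and write it as $e^{i\lambda(x^1-t)}u^\lambda$. Then
$$
 \cL u^\lambda-2\lambda(0,u_2^\lambda)=(W-V^\lambda)u^\lambda,
$$
with $W$ independent of $\lambda$. On $[0,T]$ the potentials $V^\lambda$ are supported in a fixed ball, are bounded in $H^{1/8}$, and have time derivatives bounded in $H^{-2}$. So along a sequence $\lambda\to\infty$ we have $V^\lambda\to V$ strongly and $u^\lambda\to u$ weakly in $L^2([0,T]\times\R^2)$. The limit satisfies $u_2=0$ and
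$$
 (\partial_t+\partial_1)u_1=i(W-V)_{11}u_1,\qquad u_1(0)=f .
$$
On almost every characteristic this is an ODE, and $(W-V)_{11}$ is real and integrable there. Hence $|u_1(t,x)|=|f(x^1-t,x^2)|$. No $L^2$ norm is lost in the limit, so the convergence is strong, and $\mathbf J\to(|f(x^1-t,x^2)|^2,0)$ in $L^1([0,T]\times\R^2)$.

Now let $|f|^2$ concentrate at the origin, and choose $\lambda$ large for each $f$. We obtain a sequence of solutions for which, for all $t\le T$ and $\xi\ne0$,
$$
 R_+(t,\xi)\longrightarrow-Q\,\frac{\xi_2}{|\xi|}\int_0^te^{it'(|\xi|-\xi_1)}dt'.
$$
Fix $t>0$. On the region $\xi_1/2\le t\xi_2^2\le\xi_1$, with $\xi_1$ large, the limit has modulus at least $c_tQ\xi_1^{-1/2}$. Its square, multiplied by $\angles\xi^{-1/2}$, has integral at least $c\int^\infty d\xi_1/\xi_1=\infty$. The theorem follows from \eqref{Radiation} and Fatou's lemma. \qed

\section{Proof of the collapse theorem}\label{CollapseSec}

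We use the null coordinates
$$
 s=\tfrac12(x^1-t),\qquad v=\tfrac12(x^1+t),\qquad y=x^2 .
$$
Charge can only move towards smaller $s$. Our field has an oscillating longitudinal component which focuses the charge onto the light ray $s=y=0$, by the alternating gradient principle of accelerator physics \cite{CLS}. Two plane wave pulses, of the kind solved by Volkov \cite{Vo}, hold the charge in a thin layer at the beginning and at the end. The reduction of the Dirac equation to a Schr\"odinger equation in a null variable is classical; see \cite{BG}.

We may assume $-1\le\sigma<-3/4$, since $\cD^{-1}$ embeds densely in $\cD^\sigma$ for $\sigma<-1$. Fix $0<\nu<1/100$ with
\begin{equation}\label{nu}
 \tfrac14-2\nu-(\sigma+1)(1+2\nu)>0 .
\end{equation}
Choose regular data $(\psi_*,F_*)$ and $\delta>0$ such that $\mathcal O$ contains the ball of radius $3\delta$ about them. Constants $C_*$ depend only on these data, $\delta$ and $M$.

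The parameters are chosen in the following order. First we take $T,\varepsilon<1/2$, small in terms of $C_*$ and $\delta$. Then we take a function $\varphi(v)$ with
$$
 \widehat\varphi\in C_c^\infty(\R),\qquad2\norm\varphi_{L^2}^2=1,\qquad\norm{(v-T/2)\varphi}_{L^2}\le\varepsilon T .
$$
Finally we take $s_0$ small, and put $s_j=2^{-j}s_0$ for $j\ge1$. Implicit constants may depend on $\varphi$ and $\nu$, but not on $s_0$ or $j$. We write $o(1)$ for quantities tending to zero with $s_0$, uniformly in $j$.

\subsection{The field}
Let $\vartheta_j(s)$ be smooth, positive and nondecreasing, equal to $s$ on $[s_j,s_0]$, and constant for $s\le s_j/2$ and for $s\ge2s_0$. We take the two transitions to be dilates of fixed profiles. With a fixed real, nonzero $\chi_0\in C_c^\infty((1,2))$, set
$$
 G=\vartheta_j^{-\nu}+\nu^{-1}\sin(\vartheta_j^{-\nu}),\qquad
 a=\sum_{r\in\{s_j/4,\,2s_0\}}\partial_s\bigl[r^{1/2}\chi_0(s/r)\sin(r^{-1-2\nu}s)\bigr].
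$$
The pulse at scale $r$ is $O(r^{-1/2-2\nu})$, and $\int_r^{2r}a^2ds\sim r^{-4\nu}$. The function $G$ is constant on the support of each pulse. Consider the potential
\begin{equation}\label{Model}
 A^{\mathrm{mod}}=-G(s)\,dv-a(s)\,dy-\tfrac14y^2G''(s)\,ds .
\end{equation}
Its field is $\mathbf E=\nabla^\perp\Psi$, $B=\partial_1\Psi=-\partial_t\Psi$, where $\Psi=\frac12yG'(s)-a(s)$. Since $\square\Psi=0$, this field solves the vacuum Maxwell equations.

Let $\Psi_j=\chi(y/\sqrt s)\Psi|_{t=0}$, where $\chi\in C_c^\infty(\R)$ equals $1$ on $[-2,2]$. Then $\Psi_j\in C_c^\infty(\R^2)$. Put $F^{(j)}=(\nabla^\perp\Psi_j,\partial_1\Psi_j)$. The part of $\Psi_j$ at $s\sim r$ is $O(r^{-1/2-2\nu})$, has gradient $O(r^{-3/2-4\nu})$, and lives on a set of area $O(r^{3/2})$. Its $H^{\sigma+1}$ norm is therefore bounded by $r$ to the power in \eqref{nu}. For $j'>j$, $\Psi_j-\Psi_{j'}$ is supported in $s\le s_j$. Hence $\Psi_j$ converges in $H^{\sigma+1}$, and $F^{(j)}$ converges in $\cF^\sigma$, with norm $o(1)$.

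Let $A^{(j)}$ be the free wave with $A_0^{(j)}=0$ generated by $F^{(j)}$, as in section \ref{Main}. The backward light cone
$$
 \{t\ge0,\ s>0,\ y^2<4s(1-v)\}
$$
is convex, and the cutoff equals $1$ on its base. By finite speed of propagation, $A^{(j)}=A^{\mathrm{mod}}+d\lambda_j$ in this cone, for a smooth real function $\lambda_j$. The cone contains
$$
 \Sigma=\{0\le t\le T,\ s_j/4\le s\le4s_0,\ |y|\le\sqrt s\}.
$$

\subsection{An exact solution}
We solve $\cL\phi=A_\mu^{\mathrm{mod}}\bal^\mu\phi$ in the slab $s_j/4\le s\le4s_0$. Let $k\in\operatorname{supp}\widehat\varphi$ be the frequency dual to $v$, and put $P=k+G\sim s^{-\nu}$. After a Fourier transform in $v$, the equations become
\begin{equation}\label{Schr}
 \phi_1=-P^{-1}(D_y+a)\phi_2,\qquad
 i\partial_s\phi_2=\bigl[P^{-1}(D_y+a)^2+\tfrac14P''y^2\bigr]\phi_2 .
\end{equation}
For $a=0$, the corresponding classical equations are $y'=2p/P$, $p'=-P''y/2$. Put $\ell=s^{(1+\nu)/2}$.

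\begin{lemma}\label{Focus}
Along each classical solution, $|y|/\ell+\ell|p|$ varies by at most a bounded factor on $[s_j/4,4s_0]$.
\end{lemma}

\begin{proof}
Let $X=\bigl(s^{(\nu-1)/2}Py,\ s^{(1-\nu)/2}(2p+P'y)/P\bigr)$. Since $|sP'|\lesssim P$, we have $|X|\sim|y|/\ell+\ell|p|$. A computation gives
$$
 sX'=\begin{pmatrix}\frac{\nu-1}2&s^\nu P\\-(sP'/P)^2(s^\nu P)^{-1}&\frac{1-\nu}2\end{pmatrix}X .
$$
The matrix is bounded, which takes care of $[s_j/4,s_j]$ and $[s_0,4s_0]$. On $[s_j,s_0]$ use the variable $\zeta=s^{-\nu}$. There $s^\nu P=1+O(1/\zeta)$ and $(sP'/P)^2=(\nu+\cos\zeta)^2+O(1/\zeta)$. So
$$
 -\nu\zeta\frac{dX}{d\zeta}=\bigl(M_0+M_1'(\zeta)+O(1/\zeta)\bigr)X,\qquad
 M_0=\begin{pmatrix}\frac{\nu-1}2&1\\-\nu^2-\frac12&\frac{1-\nu}2\end{pmatrix},
$$
with $M_1$ periodic. The substitution $X=(I-M_1/(\nu\zeta))X_*$ removes the term $M_1'$. The matrix $M_0$ has zero trace and positive determinant, so it generates a bounded group. The error is integrable with respect to $d\zeta/\zeta$, and Gr\"onwall's inequality finishes the proof.
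\end{proof}

Let $(\mathsf y,\mathsf p)$ be the complex classical solution with value $(\ell,i/\ell)$ at $s_0$. Then $\im(\mathsf p\overline{\mathsf y})=1$, so the lemma gives $|\mathsf y|\sim\ell$ and $|\mathsf p|\sim1/\ell$. The Gaussian
$$
 \gamma(s,k,y)=\pi^{-1/4}\mathsf y^{-1/2}\exp\bigl(i\mathsf py^2/(2\mathsf y)\bigr)
$$
has norm one in $L^2_y$ and solves the second equation in \eqref{Schr} with $a=0$. Since $P$ is constant on each pulse, we obtain a solution of \eqref{Schr} by setting
\begin{equation}\label{Exact}
 \phi_2=\frac1{2\pi}\int e^{ikv}\widehat\varphi(k)\exp\Bigl(-\frac iP\int_{s_0}^s(2aD_y+a^2)\,ds'\Bigr)\gamma\,dk .
\end{equation}
It is Schwartz in $(v,y)$, and independent of $j$ for $s\ge s_0$. The exponential is a phase times a translation in $y$ by $O(s^{1/2+\nu})=O(\ell)$. Hence
\begin{equation}\label{Pointwise}
 |\phi_2|+s^{1/2}|\phi_1|\lesssim s^{-1/4-2\nu}\exp(-cy^2/s^{1+\nu}).
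\end{equation}

We now locate the charge. The flux through a plane $s=\text{const}$ is the probability measure $\mu_s=2(\int|\phi_2|^2dy)\,dv$. By conservation, the charge in $s'<s<s''$ at time $t$ is
\begin{equation}\label{SlabCharge}
 \mu_{s'}(v>t+s')-\mu_{s''}(v>t+s'')\le1 .
\end{equation}
In the same way, $2\iint|\phi_1|^2ds\,dy\le1$ on each plane $v=\text{const}$.

Differentiating the equation for $\gamma$ in $k$, and using unitarity, gives
$$
 \norm{\partial_k\gamma}_{L^2_y}\le\int P^{-2}\norm{D_y^2\gamma}_{L^2_y}\,ds\lesssim\int_0^{4s_0}s^{\nu-1}ds=o(1).
$$
So between the pulses $\norm{(v-T/2)\phi_2}_{L^2_{v,y}}\le\varepsilon T+o(1)$, and
$$
 \mu_s(|v-T/2|>T/4)\le C_*\varepsilon^2\qquad(s_j/2\le s\le2s_0).
$$
At $s=s_j/4$ the exponential in \eqref{Exact} equals $e^{i\mathcal I/P}$, with $\mathcal I\sim s^{-4\nu}$. Applying $i\partial_k$ to it produces the factor $\mathcal IP^{-2}=\mathcal IG^{-2}+O(s^{-\nu})$. Hence $\norm{(v-\mathcal IG^{-2})\phi_2}_{L^2_{v,y}}\lesssim s^{-\nu}$, while $\mathcal IG^{-2}\sim s^{-2\nu}$. At $s=4s_0$ the same holds with a shift of the opposite sign. By Chebyshev's inequality,
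\begin{equation}\label{Walls}
 \mu_{s_j/4}(v<1)+\mu_{4s_0}(v>-1)=o(1).
\end{equation}
In view of \eqref{SlabCharge}, we have shown that
\begin{equation}\label{Located}
 \int_{2s_0<s<4s_0}|\phi(0,x)|^2dx\ge1-C_*\varepsilon^2,\qquad
 \int_{s_j/4<s<s_j/2}|\phi(T,x)|^2dx\ge1-C_*\varepsilon^2 .
\end{equation}

\subsection{The self-interaction}
Theorem \ref{Smoothing} is not available here, so we use only the flux bounds for the true solution.

\begin{lemma}\label{Self}
Let $\psi$ be a regular solution of MD with charge at most $C_*$, and let $V=V[\psi]$. Then
$$
 \int_\Sigma|\angles{V\psi,\phi}|\,dx\,dt\le C_*T^{1/2}+o(1).
$$
\end{lemma}

\begin{proof}
By \eqref{Flux}, $\psi_1$ is bounded in $L^\infty_vL^2_{s,y}$ and $\psi_2$ in $L^\infty_sL^2_{v,y}$, on $0\le t\le T$. By \eqref{Strichartz}, $V$ is bounded in $L^2\cap L^{16/7}$ there. Let $\Sigma_r$ be the part of $\Sigma$ where $s\sim r$, for dyadic $r\lesssim s_0$. Its sections $v=\text{const}$ have area $O(r^{3/2})$.

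The entry $V_{11}$ is the convolution of $K$ with the measure $d\pi=\one_{[0,T]}(\rho-J^1)\,dx\,dt$. For a source at $(s',v',y')$, the kernel is
\begin{equation}\label{NullKernel}
 \frac1{4\pi}(s'-s)_+^{-1/2}(v-v_0)_+^{-1/2},\qquad v_0=v'+\frac{(y-y')^2}{4(s'-s)} .
\end{equation}
Only sources with $s'>0$ and $|y'|\le1$ influence $\Sigma$. The measure $\pi$ has mass at most $C_*T$, and by \eqref{Flux} its $s'$-marginal has density at most $C_*$. Hence, for all $s$,
\begin{equation}\label{Marginal}
 \int|s'-s|^{-1/2}d\pi\le C_*T^{1/2}.
\end{equation}
By Minkowski's inequality, $V_{11}$ is bounded in $L^\infty_{s,y}L^p_v(\Sigma)$ for each $p<2$, so $\norm{V_{11}}_{L^p(\Sigma_r)}\le C_pr^{3/4}$. Interpolating with $L^{16/7}$, and taking $p$ close to $2$, we get $\norm{V_{11}}_{L^2(\Sigma_r)}\lesssim r^{2/3}$. Since $|V_{12}|^2\le V_{11}V_{22}$, it follows that $\norm{V_{12}}_{L^2(\Sigma_r)}\lesssim r^{1/3}$. Using \eqref{Pointwise} and $\norm{\psi_2}_{L^2(\Sigma_r)}\lesssim r^{1/2}$,
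$$
 \int_{\Sigma_r}|V_{12}|\bigl(|\psi_1||\phi_2|+|\psi_2||\phi_1|\bigr)+V_{22}|\psi_2||\phi_2|\lesssim r^{1/12-2\nu}.
$$
These terms sum to $o(1)$.

It remains to estimate $V_{11}|\psi_1||\phi_1|$. Put
$$
 v_*=v'+\frac{(y')^2}{4s'},\qquad b(v)=\int_{s'>0}(s')^{-1/2}|v-v_*|^{-1/2}d\pi .
$$
By \eqref{Marginal}, $\norm b_{L^1(0,1)}\le C_*T^{1/2}$. The flux bounds for $\psi_1$ and $\phi_1$ through $v=\text{const}$ then give
$$
 \int_\Sigma b(v)|\psi_1||\phi_1|\le C_*T^{1/2}.
$$
On $\Sigma_r$, and for $s'\ge r^{1/8}$, we have $|v_0-v_*|\lesssim r^{3/8}$. So $V_{11}\le Cb+V'+V''$ with an absolute $C$. Here $V'$ is the part of $V_{11}$ coming from $s'<r^{1/8}$, and $V''$ is the part from $s'\ge r^{1/8}$, $0<v-v_0<r^{1/8}$.

Let $3/2\le p<2$. The bound on the marginal gives $\norm{V'}_{L^\infty_{s,y}L^p_v}\le C_pr^{1/16}$. For a fixed source contributing to $V''$, the kernel is supported in $|v-v_*|\lesssim r^{1/8}$ and has $L^p(\Sigma_r)$ norm at most $C_pr^{3/4}(s')^{-1/2}$. By H\"older's inequality in $v$ and \eqref{Marginal},
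$$
 \norm{V'+V''}_{L^1_vL^p_{s,y}(\Sigma_r)}\le C_pr^{3/4+1/24}.
$$
Since $0\le V'+V''\le V_{11}$, we can again interpolate with $L^{16/7}$, and obtain the bound $O(r^{3/4+1/30})$ in $L^1_vL^2_{s,y}(\Sigma_r)$. By \eqref{Pointwise},
$$
 \int_{\Sigma_r}(V'+V'')|\psi_1||\phi_1|\lesssim r^{1/30-2\nu},
$$
and these terms also sum to $o(1)$.
\end{proof}

\subsection{Conclusion}
Take $\chi_1\in C_c^\infty((-1,1))$ with $0\le\chi_1\le1$ and $\chi_1=1$ near $0$. Define $\Phi_j=e^{i\lambda_j}\chi_1(y/\sqrt s)\phi$ on $\Sigma$, and $\Phi_j=0$ elsewhere. By the Gaussian decay in \eqref{Pointwise}, $\Phi_j$ solves $\cL\Phi_j=A_\mu^{(j)}\bal^\mu\Phi_j$ in $\Sigma$ up to an error $o(1)$ in $L^1_tL^2_x$. It also satisfies \eqref{Located}, and $\norm{\Phi_j(t)}\le1$.

Normalize $\lambda_j$ to have mean zero on $\Omega=\Sigma\cap\{t=0,\ s>2s_0\}$. On $\Omega$ the potential \eqref{Model} is independent of $j$, and $\mathbf A^{(j)}(0)=\nabla^\perp\Delta^{-1}\partial_1\Psi_j$ converges in $L^2$. By Poincar\'e's inequality, $\lambda_j(0)$ converges in $L^2(\Omega)$, and hence so does $\Phi_j(0)$. By \eqref{Located}, there is $f\in C_c^\infty$ with $\norm f=1$ and $\norm{\Phi_j(0)-f}\le C_*\varepsilon$ for all large $j$. Take the data
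$$
 \psi_0=\psi_*\pm\delta f,\qquad F_{0,j}=F_*+F^{(j)},
$$
choosing the sign so that $|(\psi_0,f)|\ge\delta$. They are regular, and for small $s_0$ they converge to a point of $\mathcal O$.

The solution $\psi=\psi^{(j)}$ satisfies
$$
 (\cL-A_\mu^{(j)}\bal^\mu)\psi=(W_*-V[\psi])\psi,\qquad\norm{W_*}_{L^\infty}\le C_*,
$$
where $W_*$ contains the mass term and the free waves generated by $F_*$ and $\nabla\Delta^{-1}|\psi_0|^2$. Integrate $\partial_\mu\angles{\bal^\mu\psi,\Phi_j}$ over $\Sigma$. The terms with $A^{(j)}$ cancel. The boundary terms on $s=s_j/4$ and $s=4s_0$ are $o(1)$, by Cauchy-Schwarz, \eqref{Flux} and \eqref{Walls}. Lemma \ref{Self} therefore gives, for large $j$,
$$
 |(\psi(T),\Phi_j(T))|\ge\delta-C_*(\varepsilon+T^{1/2})-o(1).
$$
By \eqref{Located}, $\Phi_j(T)$ has norm at most $C_*\varepsilon$ outside the set $\{s_j/4<s<s_j/2,\ |y|\le\sqrt s\}$. With our choice of parameters, $\psi(T)$ must therefore have norm at least $\delta/2$ on this set. The set lies within distance $2\sqrt{s_j}$ of the point $(T,0)$, and Theorem \ref{Collapse} is proved. \qed

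\end{document}
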